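\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\erf}{\operatorname{erf}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Mixing times of random walks on finite unipotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to absolute constants, the mixing time of the random walk by adjacent row operations on the $d\times d$ unitriangular matrices over $\Z/q\Z$: it is of order $dq^2\log d+d^2\log q$ steps, for all $d$ and $q$. This sharpens a theorem of Nestoridi and Sly and completes the answer to a question of Stong and of Arias-Castro, Diaconis and Stanley. We also prove cutoff, with an explicit profile, when $d\to\infty$ and $d\le cq^2$. Both results extend to maximal unipotent subgroups of Chevalley groups of every type. They follow from a distortion inequality for unitary representations whose constant does not depend on the nilpotency class.
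\end{abstract}

\maketitle

\section{Introduction}

The mixing time of a random walk measures how long the walk takes to forget its starting point. On nilpotent groups of bounded class with boundedly many generators, Diaconis and Saloff-Coste \cite{DSC} showed that it is comparable to the square of the diameter. Much less is known when the class grows.

The basic example is the group $H_{q,d}$ of upper unitriangular $d\times d$ matrices over $\Z/q\Z$. Attach a Poisson clock of rate $1$ to each $i\in\{1,\dots,d-1\}$ and, when it rings, add row $i+1$ to row $i$ with a uniformly random sign. Let $D(t)$ be the total variation distance between the law of this walk at time $t$ and the uniform measure, and let $\tmix$ be the least $t$ with $D(t)\le 1/4$. The lazy walk in discrete time needs a number of steps of order $d\,\tmix$ \cite[Theorem 20.3]{LPW}; we quote all earlier results in continuous time.

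The problem of finding the order of $\tmix$ goes back to Stong \cite{Stong}, who obtained the bound $O(d^2q^2\log q)$, and to Arias-Castro, Diaconis and Stanley \cite{ADS}. Peres and Sly \cite{PS} solved it for $q=2$, where the order is $d$. For fixed $d$ and prime $q$, Diaconis and Hough \cite{DH} showed that an entry on the $k$-th diagonal mixes in time of order $q^{2/k}$. The best general result is that of Nestoridi and Sly \cite{NS}, who proved
\[
\tmix=O\big(q^2\log d+d\,e^{C(\log q)^{\kappa}}\big),
\]
with $\kappa=1/2$ for prime $q$ and $\kappa=2/3$ in general. We find the exact order. Throughout, $c$, $C$ and all implied constants are positive and absolute.

\begin{thm}\label{thm:intro1}
For all integers $q,d\ge2$, the walk on $H_{q,d}$ satisfies
\[
\tmix\asymp q^2\log d+d\log q.
\]
\end{thm}

Theorem \ref{thm:order} gives the same statement for all root systems. It is the counterpart for mixing times of the diameter estimate of Ellenberg and Tymoczko \cite{ET}.

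The term $q^2\log d$ is the order of the mixing time of the abelianisation $(\Z/q\Z)^{d-1}$. Hermon, Huang and Salez \cite{HHS} recently showed, for general nilpotent groups and under a degree condition, that a walk has the same mixing profile as its abelian projection. For our walk their condition requires $d=O(\log q)$. We reach $d$ of order $q^2$.

\begin{thm}\label{thm:intro2}
There is $c>0$ such that, if $d\to\infty$ with $d\le cq^2$, then the walk on $H_{q,d}$ has cutoff at time $q^2\log d/(4\pi^2)$, with a window of order $q^2$.
\end{thm}

The limiting profile is computed in Theorem \ref{thm:profile}. The range is optimal up to the value of $c$: when $d/q^2\to\infty$, the walk mixes more slowly than its abelianisation by an unbounded factor.

Our starting point is the idea used by El-Baz and Pagano \cite{EP} to compare the diameter of a nilpotent group with that of its abelianisation. By multilinearity of commutators, the $k$-th layer of the lower central series is \emph{distorted}: an $a$-th power there costs only about $a^{1/k}$ letters. The constants in such word length estimates necessarily grow with $k$. Our main step, Proposition \ref{prop:main}, is that this growth disappears when word length is replaced by displacement in a unitary representation. We use distortion only for commutators of length two, but at every position in a column, and we arrange the resulting estimates into a contraction.

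Several other ingredients come from earlier work. Partitioning the dual of an abelian normal subgroup is familiar from proofs of relative property (T), such as Burger's \cite{Burger}. For $k=2$, Proposition \ref{prop:main} amounts to a known estimate for Harper's operator (see \cite{BZ}), and for $q=2$ it is a form of the spectral gap of the East model, due to Aldous and Diaconis \cite{AD}. To pass to total variation we condition on one row at a time, as in \cite{PS,NS}.

We also give a short separate proof, in Theorem \ref{thm:uniform}, of the conjecture of Peres and Sly that the mixing time is of order $d$, uniformly in the prime $q$, when the random signs are replaced by uniform elements of $\Z/q\Z$. The last section lists what remains open.

\section{Random walks on finite unipotent groups}

\subsection{Root subgroups and the lower central series}

Let $\Phi$ be a reduced irreducible root system of rank $r$, with simple roots $\alpha_1,\dots,\alpha_r$ in Bourbaki's numbering. Call $q\ge2$ \emph{admissible} if it is odd in types $B,C,F$ and coprime to $6$ in type $G$; there is no condition in types $A,D,E$. For admissible $q$, let $G=U_\Phi(q)$ be the standard maximal unipotent subgroup of the Chevalley group of type $\Phi$ over $\Z/q\Z$. In type $A_{d-1}$ this is $H_{q,d}$.

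We use the following standard facts \cite[Chapter 3]{Steinberg}. Each positive root $\alpha$ gives a homomorphism $x_\alpha\colon\Z/q\Z\to G$, and every element of $G$ is uniquely a product $\prod_{\alpha>0}x_\alpha(a_\alpha)$, in any fixed order. Moreover
\[
[x_\alpha(a),x_\beta(b)]=\prod_{i,j\ge1,\ i\alpha+j\beta\in\Phi}x_{i\alpha+j\beta}(N_{\alpha\beta ij}a^ib^j)
\]
for certain integers $N_{\alpha\beta ij}$. Here $N_{\alpha\beta11}=\pm(p+1)$, where $p$ is maximal such that $\beta-p\alpha\in\Phi$, and admissibility makes this number a unit modulo $q$.

Every non-simple positive root is the sum of a simple root and a positive root. It follows that the elements $s_i=x_{\alpha_i}(1)$ generate $G$, and that the $k$-th term $G^{(k)}$ of the lower central series is generated by the root subgroups of height at least $k$. In particular $G^\ab=(\Z/q\Z)^r$. By the classification, all heights are at most $4r$ and there are at least $r^2/2$ positive roots.

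The walk $X_t$ starts at the identity and, for each $i$ at rate $1$, is multiplied on the left by $s_i^{\pm1}$ with a uniform sign. We define $D(t)$ and $\tmix$ as before, and write $D^\ab(t)$ and $\tmix^\ab$ for the same quantities on $G^\ab$.

All representations below are finite-dimensional and unitary. Put
\[
\Delta=\sum_{i=1}^r\Big(1-\frac{s_i+s_i^{-1}}2\Big),\qquad
\epsilon(v)=\Big(\sum_{i=1}^r\|s_iv-v\|^2\Big)^{1/2},
\]
so that $\langle\Delta v,v\rangle=\frac12\epsilon(v)^2$. The function $g\mapsto\|gv-v\|$ is subadditive and invariant under inversion. In particular it is at most $\epsilon(v)$ times the word length.

\subsection{Distortion in unitary representations}

For $u\in\R/\Z$, let $|u|$ be its distance to $0$, and let $\chi(u)=e^{2\pi iu}$. Then $4|u|\le|\chi(u)-1|\le2\pi|u|$.

\begin{lemma}\label{lem:multiple}
Let $0<\tau\le\tau'\le1/3$ and let $u\in\R/\Z$ satisfy $|u|\ge\tau$. Then $|au|\ge\tau'$ for some integer $1\le a\le\lceil\tau'/\tau\rceil$.
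\end{lemma}

\begin{proof}
If $|u|\ge\tau'$, take $a=1$. Otherwise $a=\lceil\tau'/|u|\rceil$ satisfies $\tau'\le a|u|<2\tau'\le1-\tau'$.
\end{proof}

\begin{prop}\label{prop:main}
Let $k\ge1$ and $z=I+E_{1,k+1}\in H_{q,k+1}$. For every vector $v$ in a representation of $H_{q,k+1}$ and every integer $n\ge1$, we have
\[
\|z^nv-v\|\le220\,n^{1/k}\epsilon(v).
\]
\end{prop}

\begin{proof}
The element $z$ is central, and the squares of both sides are additive over its eigenspaces. We may therefore assume that $z$ acts by a scalar $\chi(\theta)$ with $\theta\neq0$. Put $L=|\theta|^{-1/k}\ge1$. Since
\[
|\chi(n\theta)-1|\le2\pi\min(1,n|\theta|)\le2\pi n^{1/k}/L,
\]
it suffices to prove that
\begin{equation}\label{eq:goal}
\|v\|\le35L\,\epsilon(v).
\end{equation}

We first turn $v$ into a function. For $1\le j\le k$ put $z_j=I+E_{1,k+2-j}$ and $g_j=s_{k+1-j}$, where $s_i=I+E_{i,i+1}$, and let $\epsilon_j=\|g_jv-v\|$. The $z_j$ commute with each other, $z_1=z$ and $z_k=g_k$. For $j<k$ we have $g_j^{-1}z_{j+1}g_j=z_{j+1}z_j$, and $g_j$ commutes with the other $z_l$. Let
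\[
\Omega=\{x\in(q^{-1}\Z/\Z)^k:x_1=\theta\},
\]
and decompose the representation as $\bigoplus_{x\in\Omega}V_x$, where $z_j$ acts on $V_x$ by $\chi(x_j)$. For $j<k$ we then have $g_jV_x=V_{\sigma_jx}$, where $\sigma_j$ is the permutation of $\Omega$ that adds $x_j$ to $x_{j+1}$.

Let $f(x)$ be the norm of the component of $v$ in $V_x$, and write $\|\cdot\|_A$ for the $\ell^2$ norm on a subset $A\subset\Omega$. The reverse triangle inequality in each $V_x$ gives
\begin{equation}\label{eq:scalar}
\|f\circ\sigma_j-f\|_\Omega\le\epsilon_j\quad(j<k),\qquad\text{while}\qquad\|(\chi(x_k)-1)f\|_\Omega=\epsilon_k.
\end{equation}

Next we partition $\Omega$ according to the last large coordinate. Set $\tau_j=\frac16|\theta|L^{j-1}$, so that $\tau_1\le\dots\le\tau_k=1/(6L)$, and
\[
A_j=\{x\in\Omega:|x_j|\ge\tau_j\text{ and }|x_l|<\tau_l\text{ for all }l>j\},\qquad m_j=\|f\|_{A_j}.
\]
As $|x_1|\ge\tau_1$, the sets $A_1,\dots,A_k$ partition $\Omega$, and $\sum_jm_j^2=\|v\|^2$. We claim that
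\begin{equation}\label{eq:contract}
m_j\le\frac{m_{j+2}}{\sqrt2}+6L\epsilon_j+4L\epsilon_{j+1}\qquad(1\le j\le k),
\end{equation}
where terms with index greater than $k$ are zero.

Suppose that $j\le k-2$. For each $u$ with $|u|\ge\tau_j$, two applications of Lemma \ref{lem:multiple} give positive integers $a=a(u)\le3L$ and $b=b(u)\le2L$ such that
\[
|au|\ge2\tau_{j+1},\qquad|abu|\ge2\tau_{j+2}.
\]
The slice $\Omega_u=\{x\in\Omega:x_j=u\}$ is preserved by $\sigma_j$ and $\sigma_{j+1}$. On this slice define
\[
T=\sigma_{j+1}^b\sigma_j^a\sigma_{j+1}^{-b},\qquad T'=\sigma_j^{-a}T.
\]
These maps act on the coordinates $(x_j,x_{j+1},x_{j+2})=(u,y,w)$ by
\[
T(u,y,w)=(u,y+au,w+abu),\qquad T'(u,y,w)=(u,y,w+abu),
\]
and fix all the others. This is where distortion enters: the multiple $ab$, which may be of size $L^2$, is produced by words of length $O(L)$.

Both $T$ and $T'$ map $A_j$ into $A_{j+2}$, because $|w+abu|>\tau_{j+2}$ when $|w|<\tau_{j+2}$. They are injective, since they permute each slice. The two images of $A_j$ are disjoint, since the coordinate of index $j+1$ has size greater than $\tau_{j+1}$ on $T(A_j)$ and less than $\tau_{j+1}$ on $T'(A_j)$. Hence one of the two maps, say $S$, satisfies
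\[
\|f\circ S\|_{A_j}\le m_{j+2}/\sqrt2.
\]
Telescoping along the word defining $S$ gives
\[
\|f\circ S-f\|_{\Omega_u}\le6L\|f\circ\sigma_j-f\|_{\Omega_u}+4L\|f\circ\sigma_{j+1}-f\|_{\Omega_u}.
\]
By Minkowski's inequality in $u$ and \eqref{eq:scalar}, we get $\|f\circ S-f\|_{A_j}\le6L\epsilon_j+4L\epsilon_{j+1}$. This proves \eqref{eq:contract} for $j\le k-2$.

On $A_k$ we have $|\chi(x_k)-1|\ge2/(3L)$, so $m_k\le\frac32L\epsilon_k$. For $j=k-1$, choose $a(u)$ as above. The map $x\mapsto\sigma_{k-1}^{a(x_{k-1})}x$ injects $A_{k-1}$ into $A_k$, and the same telescoping gives $m_{k-1}\le m_k+3L\epsilon_{k-1}$. Thus \eqref{eq:contract} holds for every $j$.

Taking $\ell^2$ norms over $j$ in \eqref{eq:contract}, we obtain $\|v\|\le\|v\|/\sqrt2+10L\epsilon(v)$, which implies \eqref{eq:goal}.
\end{proof}

We now transfer this estimate to all root systems. For bounded heights we use \cite[Proposition 2.1]{EP}: if a finite group $K$ has a symmetric generating set of size $s$, with respect to which $K^\ab$ has diameter $R$, then every coset of $K^{(i+1)}$ in $K^{(i)}$ contains a word of length at most $C(i,s)R^{1/i}$. In type $A$, the next lemma is immediate from Proposition \ref{prop:main}.

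\begin{lemma}\label{lem:roots}
Let $\alpha$ be a root of height $k\ge2$. For every vector $v$ in a representation of $G$, we have
\[
\max_a\|x_\alpha(a)v-v\|=O\big(q^{\min(1/2,\,15/k)}\epsilon(v)\big).
\]
\end{lemma}

\begin{proof}
Suppose that $k\le30$. The $s_i$ in the support of $\alpha$ generate a group $U_\Psi(q)$ of bounded rank and class, whose abelianisation has diameter $O(q)$ and whose commutator subgroup contains $x_\alpha(a)$. Applying the result just quoted to each layer $i\ge2$ shows that $x_\alpha(a)$ has word length $O(\sqrt q)$, as required.

Suppose now that $k>30$, so that $\Phi$ is classical. In the usual coordinates $\alpha_i=e_i-e_{i+1}$, except that $\alpha_r$ equals $e_r$, $2e_r$, $e_{r-1}+e_r$ in types $B$, $C$, $D$ respectively. The elements $s_i,\dots,s_{j-1}$ in the support of a root $e_i-e_j$ are the standard generators of a copy of $H_{q,j-i+1}$. Proposition \ref{prop:main} therefore gives
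\begin{equation}\label{eq:typeA}
\|x_{e_i-e_j}(a)v-v\|\le220\,a^{1/(j-i)}\epsilon(v)\qquad(1\le a\le q).
\end{equation}
It remains to treat the roots $e_i+e_j$ with $j>i$, the roots $e_i$ in type $B$, and the roots $2e_i$ in type $C$. For these $k\le2(r-i)+1$, so $r-1-i\ge k/3$.

Put $\beta_j=e_j+e_r$ for $j<r$. Let $u=1$ in type $D$ and $u=2$ in types $B$ and $C$, so that $u$ is a unit. Then $x_{\beta_{r-1}}(u)$ has bounded word length. Indeed, in type $D$ it is $s_r$. Otherwise put $g=[s_{r-1},s_r]$. In type $B$ we have $[s_r,g]=x_{\beta_{r-1}}(\pm2)$, and in type $C$ we have
\[
g^2=x_{\beta_{r-1}}(\pm2)x_{2e_{r-1}}(\pm2),\qquad[s_{r-1},g]=x_{2e_{r-1}}(\pm2).
\]

The commutator formula gives, with $N$ a unit,
\begin{align*}
[x_{e_j-e_{r-1}}(a),x_{\beta_{r-1}}(u)]&=x_{\beta_j}(\pm ua)&&(j<r-1),\\
[x_{e_i-e_r}(a),x_{\beta_j}(u)]&=x_{e_i+e_j}(Nua)&&(i<j<r,\text{ or }j=i\text{ in type }C),\\
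[x_{e_i-e_r}(a),s_r]&=x_{e_i}(\pm a)x_{\beta_i}(\pm a)&&(\text{type }B).
\end{align*}
By the first identity with $a=1$ and \eqref{eq:typeA}, every $x_{\beta_j}(u)$ moves $v$ by $O(\epsilon(v))$. Now let $a$ vary, taking $j=i$ in the first identity. The three identities and \eqref{eq:typeA} show in turn that each of the remaining root subgroups moves $v$ by $O(q^{1/(r-1-i)}\epsilon(v))=O(q^{3/k}\epsilon(v))$.
\end{proof}

\begin{cor}\label{cor:gap}
There is $c_0>0$ such that, for every $k\ge2$, in every representation of $G$ without non-zero $G^{(k)}$-fixed vectors we have
\[
\Delta\ge\lambda_k:=c_0\,q^{-\min(1,\,30/k)}.
\]
\end{cor}

\begin{proof}
We may assume that the representation is irreducible. Let $\alpha$ have maximal height among the roots whose root subgroup acts non-trivially. This height is at least $k$. The image of the root subgroup is central, so it acts by a non-trivial character and $\sum_ax_\alpha(a)v=0$. Hence $\|v\|\le\max_a\|x_\alpha(a)v-v\|$, and Lemma \ref{lem:roots} applies.
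\end{proof}

In particular, once $q$ exceeds an absolute constant, the spectral gap of the walk is exactly that of its abelianisation, namely $1-\cos(2\pi/q)$, whatever the rank.

\subsection{Comparing distances to equilibrium}

Summing the bound of Corollary \ref{cor:gap} over the whole spectrum would cost a factor $\log|G|\asymp r^2\log q$. Treating one row at a time reduces this to $r\log q$.

\begin{prop}\label{prop:compare}
There are $c,C>0$ such that, for all $t\ge C(r\log q+q\log(qr))$, we have
\[
D^\ab(t)\le D(t)\le D^\ab(t)+e^{-ct/q}.
\]
The first inequality holds for all $t\ge0$.
\end{prop}

\begin{proof}
Projection does not increase total variation distance, which gives the first inequality.

Let $K_i=\langle s_i,\dots,s_r\rangle$, with $K_{r+1}$ trivial. Let $p_i\colon G\to K_i$ be the retraction that kills the root subgroups whose support meets $\{1,\dots,i-1\}$. Then $K_i=N_i\rtimes K_{i+1}$, where $N_i$ is the product of the root subgroups whose support has least element $i$. In type $A$, the group $N_i$ is the $i$-th row.

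Fix $i$, and write $N=N_i$, $M_k=N\cap G^{(k)}$ and $n_k=|N/M_{k+1}|$. The group $N$ involves at most two roots of each height in the classical types, and at most $120$ roots in the exceptional ones. Thus $n_k\le q^{60k}$ for $k\ge2$.

Write $p_i(X_t)=Y_t\,p_{i+1}(X_t)$ with $Y_t\in N$. Let $\nu_t$ be the conditional law of $Y_t$ given all clocks and signs of index greater than $i$. Let $\pi$ be the permutation representation of $K_i$ on functions on $K_i/K_{i+1}\simeq N$, and put
\[
B=1-\tfrac12\big(\pi(s_i)+\pi(s_i)^{-1}\big)\ge0.
\]
When a clock $j>i$ rings, $\nu_t$ is multiplied by $\pi(s_j^{\pm1})$. Between those rings it satisfies $\nu_t'=-B\nu_t$.

Let $P_k$ be the average of $\pi$ over $M_k$. It is an orthogonal projection, and it commutes with $\pi$ because $M_k$ is normal in $K_i$. Fix $k\ge2$, let $W$ be the image of $P_{k+1}-P_k$, and put
\[
v_t=(P_{k+1}-P_k)\nu_t,\qquad w_t=\E[v_t\otimes v_t]\in W\otimes W.
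\]
We have $\dim W\le n_k$ and, as $\nu_0$ is a point mass, $\|w_0\|=\|v_0\|_2^2\le1/|M_{k+1}|$.

Consider the representation $\rho=(\pi\circ p_i)\otimes(\pi\circ p_{i+1})$ of $G$ on $W\otimes W$. In it $s_j$ acts trivially for $j<i$, on the first factor for $j=i$, and on both factors for $j>i$. The evolution of $\nu_t$ therefore gives
\[
w_t'=-\big(\rho(\Delta)+1\otimes B\big)w_t.
\]
The subgroup $M_k\subset G^{(k)}$ acts on the first factor only, where it has no non-zero fixed vector. Corollary \ref{cor:gap} yields $\rho(\Delta)+1\otimes B\ge\lambda_k$, whence $\|w_t\|\le e^{-\lambda_kt}/|M_{k+1}|$.

If $(b_l)$ is a real orthonormal basis of $W$, then
\[
\E\|v_t\|_2^2=\Big\langle w_t,\sum_lb_l\otimes b_l\Big\rangle\le\sqrt{n_k}\,\|w_t\|.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:layer}
\E\|v_t\|_1\le\big(|N|\,\E\|v_t\|_2^2\big)^{1/2}\le n_k^{3/4}e^{-\lambda_kt/2}\le q^{45k}e^{-\lambda_kt/2}.
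\end{equation}

Summing \eqref{eq:layer} over $2\le k\le4r$ bounds $\E\|\nu_t-\eta_i\|_1$, where $\eta_i=P_2\nu_t$. Since $K_{i+1}$ acts trivially on $N/M_2\simeq\Z/q\Z$, the measure $\eta_i$ is deterministic: it is the $M_2$-invariant lift of the law at time $t$ of the simple random walk on $\Z/q\Z$. The conditioning determines $p_{i+1}(X_t)$. Consequently the law of $p_i(X_t)$ is within total variation distance $\frac12\E\|\nu_t-\eta_i\|_1$ of the convolution of $\eta_i$ with the law of $p_{i+1}(X_t)$.

We apply this for $i=1,\dots,r$. Every element of $G$ is uniquely a product of elements of $N_1,\dots,N_r$, so $\eta_1*\dots*\eta_r$ is the $G^{(2)}$-invariant lift of the law of the walk on $G^\ab$. Its distance to the uniform measure is $D^\ab(t)$. Hence
\begin{equation}\label{eq:sum}
D(t)\le D^\ab(t)+2r^2\max_{2\le k\le4r}q^{45k}e^{-\lambda_kt/2}.
\end{equation}

Finally, $kq^{\min(1,30/k)}\le k+30q$: this is clear for $k\le30$, and follows from Bernoulli's inequality otherwise. Together with $\lambda_k\ge c_0/q$, it gives
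\[
\frac{45k\log q+\log(2r^2)}{\lambda_k}=O\big(r\log q+q\log(qr)\big)\qquad(2\le k\le4r).
\]
For $C$ large the left-hand side is at most $t/4$, and the error in \eqref{eq:sum} is then at most $e^{-c_0t/(4q)}$.
\end{proof}

\section{The mixing time of unitriangular groups and more general unipotent groups}

We now combine Proposition \ref{prop:compare} with standard estimates on $G^\ab$. There the walk has $r$ independent coordinates $\xi_1,\dots,\xi_r$, with
\[
\E\chi(a\xi_i/q)=e^{-\gamma_at},\qquad\gamma_a=1-\cos(2\pi a/q).
\]
We write $\gamma=\gamma_1$, and note that $\gamma\le2\pi^2/q^2$ and $\gamma_a\ge8a^2/q^2$ for $|a|\le q/2$. Theorems \ref{thm:intro1} and \ref{thm:intro2} follow from the next two results by taking $\Phi=A_{d-1}$.

\begin{thm}\label{thm:order}
For every irreducible root system $\Phi$ of rank $r$ and every admissible $q$, the walk on $U_\Phi(q)$ satisfies
\[
\tmix^\ab\asymp q^2\log(2r),\qquad\tmix\asymp q^2\log(2r)+r\log q.
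\]
\end{thm}

\begin{proof}
By the Cauchy--Schwarz inequality and Plancherel's formula,
\[
4D^\ab(t)^2\le\Big(1+2\sum_{a\ge1}e^{-16a^2t/q^2}\Big)^r-1.
\]
Thus $D^\ab(t)\le1/8$ for $t\ge q^2\log(2r)$. Since $q\log(qr)=O(q^2\log(2r))$, this and Proposition \ref{prop:compare} give both upper bounds.

Testing against one character gives $D^\ab(t)\ge\frac12e^{-\gamma t}$. The statistic $\sum_i\cos(2\pi\xi_i/q)$ has mean $re^{-\gamma t}$ at time $t$, mean $0$ at equilibrium, and variance at most $r$ in both cases. Chebyshev's inequality gives $D^\ab(t)\ge1-8e^{2\gamma t}/r$. Hence $e^{2\gamma\tmix^\ab}\ge\max(4,3r/32)$, and
\begin{equation}\label{eq:ablower}
\tmix\ge\tmix^\ab\ge c\,q^2\log(2r).
\end{equation}

For the remaining lower bound we count words, as one does for the diameter (compare \cite{ET}). The generators $s_i$ and $s_j$ commute when $|i-j|\ge3$. Among the words of length $\ell$ representing a given element, choose one whose sequence of indices $(i_1,\dots,i_\ell)$ is lexicographically largest. Then $i_l\le i_{l-1}+2$ for all $l$, where $i_0=r$. The non-negative integers $i_{l-1}+2-i_l$ determine the sequence and have sum at most $2\ell+r$, so there are at most $\binom{3\ell+r}{\ell}\le2^{3\ell+r}$ such sequences. Allowing for signs and summing over $\ell$, the ball of radius $R$ has at most $2^{4R+r+1}$ elements.

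By Markov's inequality, the walk makes at most $4r\tmix$ steps by time $\tmix$ with probability at least $3/4$. The ball of that radius must therefore contain at least half of $G$. As $|G|\ge q^{r^2/2}$, we obtain
\[
16\tmix+3\ge\tfrac12r\log_2q.
\]
Together with \eqref{eq:ablower}, this proves the theorem.
\end{proof}

\begin{thm}\label{thm:profile}
There is $c_1>0$ such that the following holds along every sequence of groups $U_\Phi(q)$ with $q$ admissible and $r\to\infty$. If $r\le c_1q^2$, then for every $s\in\R$,
\[
D\Big(\frac{q^2}{4\pi^2}(\log r+s)\Big)\longrightarrow\erf\Big(\frac{e^{-s/2}}2\Big).
\]
If instead $r/q^2\to\infty$, then $\tmix/\tmix^\ab\to\infty$.
\end{thm}

\begin{proof}
Suppose that $r\le c_1q^2$, so that $q\to\infty$, and let $t$ be the time in the statement. Eventually $t\ge q^2\log r/40$, and $q\log(qr)=o(t)$. If $r\le q$ then $r\log q=o(t)$, and otherwise $r\log q\le c_1q^2\log r\le40c_1t$. For $c_1$ small, Proposition \ref{prop:compare} therefore gives $D(t)=D^\ab(t)+o(1)$.

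Put $w=e^{-\gamma t}$ and $\sigma^2=2e^{-s}$. Since $2\gamma t=(\log r+s)(1+O(q^{-2}))$, we have $2rw^2\to\sigma^2$. The density of $\xi_i$ with respect to the uniform measure is $1+h$, where $h$ has mean zero. As $\gamma_a\ge\frac25a^2\gamma$ for $|a|\le q/2$, Fourier inversion gives
\[
h(x)=2w\cos(2\pi x/q)+O(w^{8/5}).
\]
Let $u_1,\dots,u_r$ be independent and uniform on $\Z/q\Z$. Then
\[
\Lambda:=\sum_i\log(1+h(u_i))=\sum_ih(u_i)-\frac12\sum_ih(u_i)^2+O(rw^3).
\]
By Lindeberg's theorem, the first sum on the right converges in distribution to $\sigma Z$, with $Z$ a standard Gaussian. The second has mean $\sigma^2+o(1)$ and variance $O(rw^4)=o(1)$. It follows that
\[
D^\ab(t)=\E(1-e^\Lambda)_+\longrightarrow\E\big(1-e^{\sigma Z-\sigma^2/2}\big)_+=\P(|Z|\le\sigma/2),
\]
which is the stated limit.

If $R=r/q^2\to\infty$, then Theorem \ref{thm:order} gives $\tmix/\tmix^\ab\ge cR/\log R\to\infty$.
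\end{proof}

The factor $\log q$ in Theorem \ref{thm:intro1} reflects the bounded entropy of a random sign. For prime $q$, consider the variant of the walk on $H_{q,d}$ that adds a uniformly random multiple of row $i+1$ to row $i$. Coppersmith and Pak \cite{CP} showed that it mixes in time $O(d)$ when $q>2d^3$. Peres and Sly \cite[Theorem 2]{PS} proved the bound $O(d\log q)$, noted the lower bound of order $d$, and conjectured that the order is $d$ for all $q$. Their bound covers $q=2,3$, so the following theorem proves that conjecture. Its proof does not use distortion.

\begin{thm}\label{thm:uniform}
For every prime $q\ge5$, the walk on $H_{q,d}$ with uniform multiples satisfies $D(t)\le4^de^{-t/10}$.
\end{thm}

\begin{proof}
Consider the row with $k$ entries above the diagonal, and condition on its clock and on the history of the lower rows. As observed in \cite{PS}, those $k$ entries are uniform as soon as the values of the next row at the rings of that clock span $\F_q^k$. By induction on the rows, it suffices to bound the probability that they do not span by $4^ke^{-t/10}$.

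Take the annihilator of the values seen up to time $t$, and let $W_t\subset\F_q^k$ be its image under the lower right $k\times k$ block of $X_t$. Number the coordinates from the bottom. Then $W_0=\F_q^k$, and $W_t$ undergoes the following moves, each at rate $1$. Move $j<k$ adds $ax_j$ to $x_{j+1}$, with $a$ uniform. Move $k$ intersects $W_t$ with $\{x_k=0\}$. We must bound $\P(W_t\ne0)$.

For $0\le j\le k$ let $F_j$ be the span of the first $j$ basis vectors, and put
\[
h_j=\dim(W_t\cap F_j),\qquad y_j=2^{2h_j-j}.
\]
Move $j$ affects only $y_j$, and move $k$ replaces $y_k$ by $y_{k-1}/2$. Let $1\le j<k$. If $h_{j+1}-h_{j-1}$ is $0$ or $2$, then $y_j=\frac25(y_{j-1}+y_{j+1})$ both before and after move $j$.

Otherwise $y_{j-1}=y_{j+1}$, and the image of $W_t\cap F_{j+1}$ in $F_{j+1}/F_{j-1}$ is a line, spanned by some $(u,w)\ne0$. The new value of $y_j$ is $2y_{j-1}$ if $w+au=0$, which has probability at most $1/q\le1/5$, and is $y_{j-1}/2$ if not. Its mean is thus at most $\frac25(y_{j-1}+y_{j+1})$.

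The non-negative functions $\phi_j(t)=\E y_j-2^{-j}$ therefore satisfy $\phi_0=0$ and
\[
\phi_j'\le\tfrac25(\phi_{j-1}+\phi_{j+1})-\phi_j\quad(1\le j<k),\qquad\phi_k'=\tfrac12\phi_{k-1}-\phi_k.
\]
Their sum $\phi$ satisfies $\phi'\le-\phi/10$ and $\phi(0)\le2^{k+1}$. We conclude that $\P(W_t\ne0)\le2^k\phi_k(t)/3\le4^ke^{-t/10}$.
\end{proof}

\section{Concluding remarks}

When $d/q^2\to\infty$, Theorem \ref{thm:intro1} gives the order of the mixing time, but our argument does not give cutoff. For $q=2$, Ganguly and Martinelli \cite{GM} proved cutoff for a fixed number of columns.

\textbf{Questions:} Does the walk on $H_{q,d}$ have cutoff whenever $d\to\infty$? Does $\tmix/(d\log q)$ converge when $q$ and $d/q^2$ both tend to infinity?

Inequality \eqref{eq:goal} shows that $\Delta\ge q^{-2/k}/2450$ in every irreducible representation of $H_{q,k+1}$ with non-trivial central character. We have not tried to optimise this bound when $k$ is at most of order $\log q$.

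\textbf{Question:} Is the least eigenvalue of $\Delta$ over those representations of order $\min(1,kq^{-2/k})$, uniformly in $k$ and $q$?

\end{document}
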